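\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\titleformat{\section}[block]{\centering\Large}{\thesection}{1em}{}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\title{Inscription of Thin Cyclic Quadrilaterals in Arbitrary Jordan Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Jordan curve, with no regularity assumption, inscribes every cyclic quadrilateral whose angles are bounded away from zero and which has two sufficiently short opposite sides. The word cyclic cannot be omitted, and the threshold must depend on the curve. We use the convex hull of the curve to locate the two short sides, and a degree argument to produce the quadrilateral.
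\end{abstract}

\section{Introduction}

Let $\gamma\colon\R\to\C$ be a Jordan curve, that is, a continuous map of period $1$ that is injective on $[0,1)$. We say that $\gamma$ \textit{inscribes} a quadrilateral $Q$ if some orientation-preserving similarity carries the vertices of $Q$ into the image of $\gamma$. Toeplitz asked in \cite{Toe} whether every Jordan curve inscribes a square. Greene and Lobb proved that smooth Jordan curves inscribe every rectangle \cite{GL1}, and then that they inscribe every cyclic quadrilateral \cite{GL2}.

It is hard to pass from smooth curves to continuous ones, because quadrilaterals inscribed in smooth approximations can shrink to a point. This cannot happen for two disjoint periodic curves. For such a pair, with no regularity assumption, Hugelmeyer \cite{Hug} found a square, as conjectured by Tao \cite{Tao}, and Naseri Sadr \cite{NS} found every isosceles trapezoid. For closed curves, shrinking has been ruled out under extra hypotheses. Matschke \cite{Mat} treated convex curves and piecewise $C^1$ curves without cusps. Building on \cite{GL3}, Asano and Ike \cite{AI1} found every rectangle in rectifiable and locally monotone curves; see \cite{AI2,LP} for further classes. Barber \cite{Bar} found isosceles trapezoids with a small angle between the diagonals in curves that are locally Lipschitz graphs.

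Much less is known about an arbitrary Jordan curve. It inscribes some rectangle, by an argument of Vaughan \cite{Mey}, and all but four of its points are vertices of inscribed rectangles \cite{Sch}. Greene and Lobb recently showed that the shapes of these rectangles form a set of positive measure \cite{GL4}. These results concern rectangles only, and they do not produce an interval of shapes. Cyclic quadrilaterals have a three-dimensional space of shapes, and we prove that every Jordan curve inscribes all the shapes near one face of its boundary.

\begin{thm}
\label{main}
Let $\gamma$ be a Jordan curve and let $\eta>0$. There is an $\eps>0$ such that $\gamma$ inscribes every cyclic quadrilateral $Q$ whose angles are all at least $\eta$ and which has two opposite sides of length at most $\eps\operatorname{diam}(Q)$.
\end{thm}

The circle shows that $Q$ has to be cyclic. Moreover, $\eps$ has to depend on $\gamma$ when $\eta<\frac\pi2$. Indeed, every cyclic quadrilateral other than an isosceles trapezoid fails to be inscribed in some triangle; see \cite{Pak,Mat}. So for general cyclic quadrilaterals, the order of the quantifiers in Theorem \ref{main} cannot be improved.

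\begin{cor}
\label{trap}
For every Jordan curve $\gamma$ there is a $\theta_0>0$ such that $\gamma$ inscribes every isosceles trapezoid whose parallel sides subtend an angle less than $\theta_0$ at the intersection of the diagonals. Furthermore, for every prescribed base angle, $\gamma$ inscribes all isosceles trapezoids whose legs are sufficiently short relative to the bases.
\end{cor}

We will prove a more precise statement, which shows that being cyclic matters only for a few convex curves.

\begin{defi}
\label{thin}
Let $\delta\in(-\frac\pi2,\frac\pi2)$ and $\eps>0$. A quadrilateral $p_1p_2p_3p_4$ is \textit{$(\delta,\eps)$-thin} if the numbers
\[
\alpha=\frac{p_2-p_1}{p_1-p_3},\qquad \beta=\frac{p_4-p_3}{p_3-p_1}
\]
satisfy $0<|\alpha|,|\beta|\le\eps$, $|\arg\alpha-\frac\pi2-\delta|\le\eps$ and $|\arg\beta-\frac\pi2+\delta|\le\eps$; see Figure~\ref{fig}.

A Jordan curve is \textit{$\delta$-round} if it is strictly convex and, for every $\ph$, its points with outer normals $e^{i(\ph+\delta)}$ and $e^{i(\ph+\pi-\delta)}$ differ by a non-zero real multiple of $e^{i\ph}$.
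\end{defi}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.9]
  \draw[gray] (0,0) circle (2);
  \coordinate (A) at (18:2);
  \coordinate (B) at (33:2);
  \coordinate (D) at (150:2);
  \coordinate (E) at (160:2);
  \draw[thick,blue] (A)--(B)--(D)--(E)--cycle;
  \filldraw[red] (A) circle (1.5pt) node[right] {$p_1$};
  \filldraw[red] (B) circle (1.5pt) node[above right] {$p_2$};
  \filldraw[red] (D) circle (1.5pt) node[above left] {$p_3$};
  \filldraw[red] (E) circle (1.5pt) node[left] {$p_4$};
\end{tikzpicture}
\caption{A thin cyclic quadrilateral with $\delta>0$}
\label{fig}
\end{figure}

The pair $(\alpha,\beta)$ determines the labeled quadrilateral up to orientation-preserving similarity. The $0$-round curves are the curves of constant width, and smooth $\delta$-round curves with $\delta\neq0$ were studied by Gutkin \cite{Gut}.

\begin{thm}
\label{precise}
Let $\gamma$ be a Jordan curve and let $\delta\in(-\frac\pi2,\frac\pi2)$. There is an $\eps>0$ such that $\gamma$ inscribes every cyclic $(\delta,\eps)$-thin quadrilateral. If $\gamma$ is not $\delta$-round, then for some $\eps>0$ it inscribes every $(\delta,\eps)$-thin quadrilateral, cyclic or not.
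\end{thm}

These results do not settle the problem of Toeplitz, and they do not exhibit one quadrilateral that is inscribed in all Jordan curves. The following question would be a natural next step.

\begin{que}
Can the angle $\theta_0$ in Corollary \ref{trap} be chosen independently of $\gamma$?
\end{que}

As in the periodic problem, shrinking is impossible in our argument because the vertices come in two pairs that stay a definite distance apart. An arbitrary curve has no tangent lines, but at a point of the boundary of its convex hull, all of its chords obey one-sided inequalities. We use these inequalities as boundary conditions for a degree argument. If the curve doubles back and spoils them, we show that it supplies a new boundary condition at the place where it does so.

The identity in Lemma \ref{ridge} that makes cyclic quadrilaterals special is a limiting form of the area argument of Karasev \cite{Kar} and Tao \cite{Tao}, which Matschke \cite{Mat} used for convex curves. The continuous argument of a chord goes back to Hopf \cite{Hop}, and trapping a solution between a subsolution and a supersolution is a familiar device for billiards and twist maps. Symplectic geometry enters only for $\delta$-round curves, where we appeal to \cite{GL2}.

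\section{Convex Setting}

Relabeling the vertices as $p_3p_4p_1p_2$ exchanges $\alpha$ and $\beta$, and replaces $\delta$ by $-\delta$. A curve is $\delta$-round if and only if it is $(-\delta)$-round. We therefore fix $\delta\in[0,\frac\pi2)$ and put
\[
\omega=\frac\pi2-\delta .
\]
We write $\langle\cdot,\cdot\rangle$ for the Euclidean inner product on $\C$. For $\ph\in\R$, define
\[
g_\ph(z)=\operatorname{Im}(e^{-i\ph}z).
\]
Thus $g_\ph(z)$ has the sign of $\sin(\arg z-\ph)$.

Let $H$ be the convex hull of $\gamma$. The \textit{normal cone} at $P\in\partial H$ is the interval of directions $\ph$, modulo $2\pi$, for which $P$ maximizes $\langle\cdot,e^{i\ph}\rangle$ on $H$. Since $H$ is bounded and contains a disk, there is an $r\in(0,\pi)$ such that all normal cones have length at most $\pi-r$. If $\ph<\ph'<\ph+\pi$, and $P\neq P'$ are maximizers for $\ph$ and $\ph'$ respectively, then $\langle P'-P,e^{i\ph}\rangle\le0\le\langle P'-P,e^{i\ph'}\rangle$. Hence
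\begin{equation}
\label{chord}
P'-P\ \text{ has an argument in }\ \Big[\ph+\frac\pi2,\ \ph'+\frac\pi2\Big].
\end{equation}

The maximizers for $\ph$ form a point or a segment. We call $\ph$ \textit{regular} in the first case, which holds for all but countably many $\ph$. Let $z(\ph)$ be the last maximizer in the counterclockwise order. It is an extreme point of $H$, so it lies on $\gamma$. The function $z$ is right-continuous and has left limits, and
\begin{equation}
\label{jump}
z(\ph)-z(\ph-)=\ell(\ph)\,ie^{i\ph},
\end{equation}
where $\ell(\ph)\ge0$ vanishes exactly when $\ph$ is regular.

Two disjoint subarcs of $\gamma$ cannot join interlaced pairs of points of $\partial H$. So $\gamma$ visits the points of $\gamma\cap\partial H$ in their cyclic order, and we orient $\gamma$ to make this order counterclockwise. There is then a non-decreasing function $a\colon\R\to\R$ with
\[
\gamma(a(\ph))=z(\ph),\qquad a(\ph+2\pi)=a(\ph)+1,
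\]
and $a$ is continuous at every regular direction.

Let $S=\{(s,t): s<t<s+1\}$. This strip is convex, and $\gamma(t)-\gamma(s)$ does not vanish on it.

\begin{lem}
\label{lift}
There is a continuous argument $\Theta\colon S\to\R$ of $\gamma(t)-\gamma(s)$ such that, for every $\ph\in\R$,
\[
\Theta(s,a(\ph))\in\Big[\ph-\frac\pi2,\ph+\frac\pi2\Big],\qquad
\Theta(a(\ph),t)\in\Big[\ph+\frac\pi2,\ph+\frac{3\pi}2\Big]
\]
whenever these pairs lie in $S$.
\end{lem}
\begin{proof}
Take any continuous argument $\Theta$. The curve lies on one side of the supporting line at $z(\ph)$. By continuity, there are integers $l(\ph)$ and $k(\ph)$ such that the two inclusions hold after the intervals are shifted by $2\pi l(\ph)$ and $2\pi k(\ph)$ respectively.

Suppose $|\ph'-\ph-\pi|<r$. Then $z(\ph)\ne z(\ph')$, so $(a(\ph),a(\ph'))\in S$. The value of $\Theta$ at this point is within $\frac\pi2$ of both $\ph+\pi+2\pi k(\ph)$ and $\ph'+2\pi l(\ph')$. This forces $k(\ph)=l(\ph')$. It follows that $k$ and $l$ are locally constant, hence constant and equal. Subtract $2\pi k$ from $\Theta$.
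\end{proof}

If $\gamma$ were smooth and convex, the short sides of a thin quadrilateral with long sides in the direction $\ph$ would lie near the points
\[
p(\ph)=z(\ph+\delta),\qquad q(\ph)=z(\ph+\pi-\delta).
\]
Their parameters are $u(\ph)=a(\ph+\delta)$ and $v(\ph)=a(\ph+\pi-\delta)$. We measure how far $p(\ph)-q(\ph)$ is from having the direction $\ph$ by
\[
m(\ph)=g_\ph\big(p(\ph)-q(\ph)\big).
\]
Call $\ph$ \textit{good} if $\ph+\delta$ and $\ph+\pi-\delta$ are both regular. The functions $p,q,u,v$ are continuous at good directions.

\begin{lem}
\label{monotone}
Suppose $\ph\le\ph'$ and $\chi$ all lie in an interval of length less than $\omega$. Then
\[
g_\chi(p(\ph))\le g_\chi(p(\ph')),\qquad g_\chi(q(\ph))\ge g_\chi(q(\ph')),
\]
and each inequality is strict unless its two points coincide.
\end{lem}
\begin{proof}
By \eqref{chord}, the vectors $p(\ph')-p(\ph)$ and $q(\ph')-q(\ph)$, when non-zero, have arguments in $\chi+(2\delta,\pi)$ and $\chi+(\pi,2\pi-2\delta)$ respectively.
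\end{proof}

\begin{lem}
\label{ridge}
If $\gamma$ is not $\delta$-round, then there are $\ph_1\le\ph_2$ with the following properties.
\begin{enumerate}[(a)]
\item Every $\ph\in[\ph_1,\ph_2]$ is good, and $p(\ph)-q(\ph)$ is a positive multiple of $e^{i\ph}$.
\item There are $\ph_-<\ph_1$ and $\ph_+>\ph_2$, arbitrarily close to $\ph_1$ and $\ph_2$, with $m(\ph_-)>0>m(\ph_+)$.
\end{enumerate}
\end{lem}
\begin{proof}
The support function $h$ of $H$ is Lipschitz, and $z(\ph)=(h(\ph)+ih'(\ph))e^{i\ph}$ for regular $\ph$. For good $\ph$ we get
\[
m(\ph)=\sin\delta\,\big(h(\ph+\delta)-h(\ph+\pi-\delta)\big)+\cos\delta\,\big(h'(\ph+\delta)+h'(\ph+\pi-\delta)\big).
\]
Therefore $\int_0^{2\pi}m=0$, and the continuous function $M(\ph)=\int_0^\ph m$ is periodic.

Let $\ph$ be a point where $M$ attains its maximum. Then $m(\ph-)\ge0\ge m(\ph)$. On the other hand, \eqref{jump} gives
\[
m(\ph)-m(\ph-)=\big(\ell(\ph+\delta)+\ell(\ph+\pi-\delta)\big)\cos\delta .
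\]
So $\ph$ is good and $m(\ph)=0$.

We claim that $p(\ph)\ne q(\ph)$. Suppose both points equal $P$. Since normal cones are shorter than $\pi$, we have $\delta>0$, and the normal cone at $P$ contains $[\ph+\delta,\ph+\pi-\delta]$. Let $\nu$ be its upper endpoint, and put $\ph_0=\nu-\pi+\delta\ge\ph$. On $[\ph,\ph_0)$ we have $p=q=P$, so $M(\ph_0)=M(\ph)$. For $\ph'$ slightly larger than $\ph_0$ we have $p(\ph')=P\neq q(\ph')$. By \eqref{chord}, the vector $P-q(\ph')$ has an argument in $[\ph_0+\omega,\ph'+\omega]\subset(\ph',\ph'+\pi)$. Thus $m(\ph')>0$ for all such $\ph'$, which contradicts the maximality of $M(\ph)$.

It follows that $p(\ph)-q(\ph)$ is a non-zero real multiple of $e^{i\ph}$. The multiple is positive because $p(\ph)$ maximizes $\langle\cdot,e^{i(\ph+\delta)}\rangle$.

If $M$ is constant, these conclusions hold for every $\ph$. Then $H$ is strictly convex, so $\partial H\subset\gamma$. Hence $\gamma=\partial H$, and $\gamma$ is $\delta$-round. Otherwise, let $[\ph_1,\ph_2]$ be a connected component of the set where $M$ is maximal. We have just proved (a). Part (b) holds because $M$ takes smaller values arbitrarily close to this interval on each side.
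\end{proof}

We call $[\ph_1,\ph_2]$ the \textit{ridge}. It may be a single direction. We have no control over $\gamma$ near the four points $p(\ph_j)$ and $q(\ph_j)$ beyond Lemma \ref{lift}.

\section{A Degree Argument}

Let us call $\gamma$ \textit{flexible} if, for some $\eps>0$, it inscribes every $(\delta,\eps)$-thin quadrilateral. In this section we give two criteria for flexibility.

A \textit{state} is a tuple $(x,\kappa,x',\kappa')$ with $(x,x')\in S$ and $\kappa,\kappa'\in[0,1]$. The states form a convex set. A state and two small numbers $y,y'>0$ determine the parameters
\[
s=x-\kappa y,\qquad t=s+y,\qquad s'=x'-\kappa'y',\qquad t'=s'+y'
\]
of two short chords. The first chord ends at $\gamma(x)$ when $\kappa=1$, and starts there when $\kappa=0$. Define
\[
\psi(x,x')=\Theta(x,x')-\pi ,
\]
which is an argument of $\gamma(x)-\gamma(x')$, and put
\[
F=\Theta(s,t)-\psi(x,x')-\frac\pi2-\delta,\qquad
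F'=\Theta(s',t')-\psi(x,x')-\frac{3\pi}2+\delta .
\]
These are the errors in the directions of the two chords.

We say that $F<0$ \textit{holds along} a path of states if there are $\mu,y_0>0$ such that $F\le-\mu$ at every state of the path and for all $y,y'\in(0,y_0]$. We read other strict inequalities in the same uniform way, also at a single state.

\begin{defi}
A state is \textit{low} if $F<0$ and $F'<0$ hold at it, and \textit{high} if $F>0$ and $F'>0$ hold at it. A path of states is \textit{positive} if it is a concatenation of finitely many paths, along each of which one of the inequalities
\[
F<0,\qquad F'>0,\qquad F'-F>0
\]
holds. It is \textit{negative} if the same is true with these three inequalities reversed.
\end{defi}

We will use the Poincar\'e--Miranda theorem \cite{Kul}. It says that a continuous map from a product of $n$ compact intervals to $\R^n$ has a zero if, for each $j$, its $j$-th component is non-positive on one of the two faces transverse to the $j$-th interval and non-negative on the other.

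\begin{prop}
\label{degree}
Suppose a low state is joined to a high state by both a positive path and a negative path. Then $\gamma$ is flexible.
\end{prop}
\begin{proof}
For $\lambda\in[0,1]$, let $G_\lambda=\lambda F'-(1-\lambda)F$. Along each piece of the positive path, $G_\lambda>0$ holds for one of $\lambda=0,1,\frac12$. At the junction of two pieces it holds for two such values, and hence for all values between them. We let the path pause at each junction while $\lambda$ changes. This gives a continuous family of pairs (state, $\lambda$), indexed by $\xi\in[0,1]$, along which $G_\lambda>0$ holds. In the same way, the negative path gives a family along which $G_\lambda<0$ holds.

Interpolate linearly between the two families, with the negative one at $\xi'=0$ and the positive one at $\xi'=1$. We obtain a state and a number $\lambda$ that depend continuously on $(\xi,\xi')\in[0,1]^2$. The state is low on the side $\xi=0$ and high on the side $\xi=1$. Choose $\mu,y_0>0$ that work for all the inequalities just mentioned.

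Write $(p_1,p_2,p_3,p_4)=(\gamma(s),\gamma(t),\gamma(s'),\gamma(t'))$. The states in our square form a compact set. After decreasing $y_0$, we may therefore assume that for all $(\xi,\xi')$ and all $y,y'\in(0,y_0]$,
\[
s<t<s'<t'<s+1,\qquad |\psi(s,s')-\psi(x,x')|\le\frac\mu4,\qquad b\le|p_1-p_3|\le B,
\]
where $b$ and $B$ are positive constants. Since $\gamma$ is a Jordan curve, we may also decrease $b$ so that $|p_2-p_1|\ge b$ when $y=y_0$, and $|p_4-p_3|\ge b$ when $y'=y_0$.

Let $\eps=\min(\mu/4,\,b/B)$, and let $\alpha,\beta$ be the numbers associated to a $(\delta,\eps)$-thin quadrilateral. Put
\[
f=\Theta(s,t)-\psi(s,s')-\arg\alpha,\qquad f'=\Theta(s',t')-\psi(s,s')-\pi-\arg\beta .
\]
Then $|f-F|\le\mu/2$ and $|f'-F'|\le\mu/2$. By uniform continuity, there is a $y_1\in(0,y_0)$ such that $|\gamma(t)-\gamma(s)|\le b\min(|\alpha|,|\beta|)$ whenever $t-s=y_1$. Consider the map
\[
\big(f+f',\quad \lambda f'-(1-\lambda)f,\quad |p_2-p_1|-|\alpha||p_1-p_3|,\quad |p_4-p_3|-|\beta||p_1-p_3|\big)
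\]
of the variables $(\xi,\xi',y,y')\in[0,1]^2\times[y_1,y_0]^2$. Each component is non-positive when the corresponding variable is smallest, and non-negative when it is largest. So the map has a zero.

The vanishing of the first two components gives $f=f'=0$. Together with the last two, this says that $p_2-p_1=\alpha(p_1-p_3)$ and $p_4-p_3=\beta(p_3-p_1)$. As $p_1\neq p_3$, we have found the required inscription.
\end{proof}

The convex hull supplies the inequalities we need.

\begin{lem}
\label{rules}
The following hold for every $\ph\in\R$ and every state, with $\psi=\psi(x,x')$.
\begin{enumerate}[(a)]
\item If $x=u(\ph)$, then $F\le\ph-\psi$ when $\kappa=1$, and $F\ge\ph-\psi$ when $\kappa=0$.
\item If $x'=v(\ph)$, then $F'\le\ph-\psi$ when $\kappa'=1$, and $F'\ge\ph-\psi$ when $\kappa'=0$.
\item If $x=u(\ph)$ or $x'=v(\ph)$, then $\psi-\ph$ has the same sign as $g_\ph(\gamma(x))-g_\ph(\gamma(x'))$.
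\end{enumerate}
\end{lem}
\begin{proof}
For (a) and (b), apply Lemma \ref{lift} to the short chords. For (c), the same lemma applied to $(x,x')$ gives $|\psi-\ph|\le\frac\pi2+\delta<\pi$, so $\psi-\ph$ has the sign of $\sin(\psi-\ph)$.
\end{proof}

The arc of $\gamma$ between two points of $\partial H$ can overhang either of them, and then Lemma \ref{rules} may give the wrong signs. We now show how to cut such an arc down to a usable one.

A \textit{window} is a pair $\ph_-<\ph_+$ with $\ph_+-\ph_-<\omega$. Fix a window, a number $\tau\in\{\delta,-\delta\}$, and real numbers $c_\pm$. Write
\[
g_\pm=g_{\ph_\pm},\qquad b_\pm=a(\ph_\pm+\tau),\qquad C=\{g_-\ge c_-,\ g_+\le c_+\}.
\]
The set $C$ is a closed sector. Note that $b_-\le b_+<b_-+1$, because normal cones are shorter than $\pi$.

\begin{defi}
A \textit{$\tau$-block} in $C$ is an interval $J=[j_-,j_+]\subset[b_-,b_+]$, possibly a single point, together with numbers $\kappa_\pm\in\{0,1\}$, such that $J$ contains $b_-$ or $b_+$, $\gamma(J)\subset C$, and for all small $y>0$,
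\begin{align*}
\Theta\big(j_--\kappa_-y,\ j_-+(1-\kappa_-)y\big)&\le\ph_-+\tau+\frac\pi2,\\
\Theta\big(j_+-\kappa_+y,\ j_++(1-\kappa_+)y\big)&\ge\ph_++\tau+\frac\pi2 .
\end{align*}
\end{defi}

\begin{lem}
\label{blocks}
There is a $\tau$-block in $C$ in each of the following cases.
\begin{enumerate}[(a)]
\item The point $\gamma(b_-)$ is interior to $C$, the arc $\gamma|_{[b_-,b_+]}$ meets $\partial C$, and it first does so on the line $g_-=c_-$.
\item The point $\gamma(b_+)$ is interior to $C$, the arc $\gamma|_{[b_-,b_+]}$ meets $\partial C$, and it last does so on the line $g_+=c_+$.
\item Both $\gamma(b_-)$ and $\gamma(b_+)$ are interior to $C$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lift}, the first inequality in the definition holds for $(j_-,\kappa_-)=(b_-,1)$, and the second for $(j_+,\kappa_+)=(b_+,0)$. Now let $b_-\le s_0<t_0\le b_+$. We make two observations.
\begin{enumerate}[(i)]
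\item If $g_-(\gamma(s))>g_-(\gamma(t_0))$ for all $s\in[b_-,s_0]$, then $\Theta(s_0,t_0)>\ph_-+\pi$.
\item If $g_+(\gamma(t))<g_+(\gamma(s_0))$ for all $t\in[t_0,b_+]$, then $\Theta(s_0,t_0)<\ph_+$.
\end{enumerate}
In (i), the sine of $\Theta(s,t_0)-\ph_-$ is negative for $s\in[b_-,s_0]$. At $s=b_-$ this angle lies in $(0,2\pi)$ by Lemma \ref{lift}. Hence it starts in $(\pi,2\pi)$ and stays there. In (ii), the sine of $\Theta(s_0,t)-\ph_+$ is negative for $t\in[t_0,b_+]$. At $t=b_+$ this angle lies in $(-\pi,\pi)$, so it stays in $(-\pi,0)$.

In case (a), let $t_1$ be the first time the arc meets $\partial C$. By (i), for all small $y>0$,
\[
\Theta(t_1-y,t_1)>\ph_-+\pi>\ph_++\tau+\frac\pi2 .
\]
So $[b_-,t_1]$ is a block with $\kappa_\pm=1$. In case (b), let $t_2$ be the last time the arc meets $\partial C$. By (ii), for all small $y>0$,
\[
\Theta(t_2,t_2+y)<\ph_+<\ph_-+\tau+\frac\pi2 .
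\]
So $[t_2,b_+]$ is a block with $\kappa_\pm=0$.

In case (c), if the arc stays in $C$ then $[b_-,b_+]$ is a block. Otherwise $t_1$ and $t_2$ are both defined, and we claim that (a) or (b) applies. If neither does, then
\[
g_-(\gamma(t_1))>c_-=g_-(\gamma(t_2)),\qquad g_+(\gamma(t_2))<c_+=g_+(\gamma(t_1)).
\]
In particular $t_1<t_2$. The arc is interior to $C$ before $t_1$ and after $t_2$, so both observations apply to $(s_0,t_0)=(t_1,t_2)$. They give $\ph_-+\pi<\Theta(t_1,t_2)<\ph_+$, which is impossible.
\end{proof}

A \textit{right block} in $C$ is a $\delta$-block. It is a subinterval of $[u(\ph_-),u(\ph_+)]$. Given real numbers $c'_\pm$, consider the opposite sector
\[
C'=\{g_-\le c'_-,\ g_+\ge c'_+\}=\{g_{\ph_-+\pi}\ge-c'_-,\ g_{\ph_++\pi}\le-c'_+\}.
\]
A \textit{left block} in $C'$ is a $(-\delta)$-block for the window $(\ph_-+\pi,\ph_++\pi)$. It is a subinterval of $[v(\ph_-),v(\ph_+)]$, and Lemma \ref{blocks} applies to it as well.

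\begin{prop}
\label{twoblocks}
Suppose $c_->c'_-$ and $c_+<c'_+$. If there are a right block in $C$ and a left block in $C'$, then $\gamma$ is flexible.
\end{prop}
\begin{proof}
Denote the blocks by $(J,\kappa_\pm)$ and $(J',\kappa'_\pm)$, with $J=[j_-,j_+]$ and $J'=[j'_-,j'_+]$. For $(x,x')\in J\times J'$ we have
\[
g_-(\gamma(x)-\gamma(x'))>0>g_+(\gamma(x)-\gamma(x')).
\]
So $\gamma(x)-\gamma(x')$ is non-zero and has an argument in $(\ph_-,\ph_+)$. Since $a$ is monotone, $x\le x'\le x+1$, and therefore $J\times J'\subset S$.

The interval $J$ contains $u(\ph_-)$ or $u(\ph_+)$, and at this value of $x$ Lemma \ref{lift} gives $|\psi-\ph_-|<\pi$ or $|\psi-\ph_+|<\pi$ respectively. As $J\times J'$ is connected, we conclude that $\ph_-<\psi<\ph_+$ on all of it. By compactness and the definition of a block, the following hold:
\begin{align*}
&F<0\ \text{ when }(x,\kappa)=(j_-,\kappa_-), &&F>0\ \text{ when }(x,\kappa)=(j_+,\kappa_+),\\
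&F'<0\ \text{ when }(x',\kappa')=(j'_-,\kappa'_-), &&F'>0\ \text{ when }(x',\kappa')=(j'_+,\kappa'_+).
\end{align*}
Thus $(j_-,\kappa_-,j'_-,\kappa'_-)$ is low and $(j_+,\kappa_+,j'_+,\kappa'_+)$ is high. Moving first $(x',\kappa')$ and then $(x,\kappa)$ joins these states by a positive path. Moving them in the other order gives a negative path. Now apply Proposition \ref{degree}.
\end{proof}

\section{Proof of the Main Theorem}

\begin{prop}
\label{flexible}
If $\gamma$ is not $\delta$-round, then it is flexible.
\end{prop}
\begin{proof}
Let $[\ph_1,\ph_2]$ be the ridge from Lemma \ref{ridge}. For $\ph_\pm$ as in part (b) of that lemma, write $g_\pm=g_{\ph_\pm}$ and choose numbers $c_\pm$, $c'_\pm$ with
\begin{equation}
\label{levels}
g_-(q(\ph_-))<c'_-<c_-<g_-(p(\ph_-)),\qquad g_+(p(\ph_+))<c_+<c'_+<g_+(q(\ph_+)).
\end{equation}

Suppose first that $\ph_2-\ph_1<\omega$. We can then take $(\ph_-,\ph_+)$ to be a window. By Lemma \ref{monotone}, both points $p(\ph_\pm)$ are interior to $C$, and both points $q(\ph_\pm)$ are interior to $C'$. Lemma \ref{blocks}(c) and Proposition \ref{twoblocks} show that $\gamma$ is flexible.

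From now on, assume $\ph_2-\ph_1\ge\omega$. We proceed in three steps.

\medskip
\noindent\textit{Step 1: both points move along the ridge.} Let $[\ph,\ph+\omega]$ be contained in the ridge. The vector $p(\ph)-q(\ph)$ is non-zero and perpendicular to $e^{i(\ph+\omega+\delta)}$. Since $p(\ph+\omega)$ is the unique maximizer in this direction, $p(\ph+\omega)\ne p(\ph)$. Likewise, $p(\ph+\omega)-q(\ph+\omega)$ is non-zero and perpendicular to $e^{i(\ph+\pi-\delta)}$, so $q(\ph+\omega)\ne q(\ph)$.

By continuity there is a $\sigma\in(0,\omega)$ such that the directions
\[
\chi_1=\ph_1+\sigma,\qquad\chi_2=\ph_2-\sigma
\]
satisfy $p(\chi_j)\ne p(\ph_j)$ and $q(\chi_j)\neq q(\ph_j)$ for $j=1,2$. Put
\[
l_j=g_{\chi_j}(p(\chi_j))=g_{\chi_j}(q(\chi_j)).
\]
Lemma \ref{monotone} gives
\[
g_{\chi_1}(p(\ph_1))<l_1<g_{\chi_1}(q(\ph_1)),\qquad g_{\chi_2}(q(\ph_2))<l_2<g_{\chi_2}(p(\ph_2)).
\]
The four arcs
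\begin{align*}
A_-&=\gamma\big([u(\ph_-),u(\ph_1)]\big), & A'_-&=\gamma\big([v(\ph_-),v(\ph_1)]\big),\\
A_+&=\gamma\big([u(\ph_2),u(\ph_+)]\big), & A'_+&=\gamma\big([v(\ph_2),v(\ph_+)]\big)
\end{align*}
shrink to points as $\ph_-\to\ph_1$ and $\ph_+\to\ph_2$. Choose $\ph_\pm$ so close to the ridge that $(\ph_-,\chi_1)$ and $(\chi_2,\ph_+)$ are windows, and
\begin{equation}
\label{ends}
\max_{A_-}g_{\chi_1}<l_1<\min_{A'_-}g_{\chi_1},\qquad \max_{A'_+}g_{\chi_2}<l_2<\min_{A_+}g_{\chi_2}.
\end{equation}
Then fix the numbers in \eqref{levels}.

\medskip
\noindent\textit{Step 2: the four arcs do not overhang.} We show that $\gamma$ is flexible unless
\begin{equation}
\label{noover}
g_->c_-\text{ on }A_-,\qquad g_-<c'_-\text{ on }A'_-,\qquad g_+<c_+\text{ on }A_+,\qquad g_+>c'_+\text{ on }A'_+ .
\end{equation}

Suppose one of the first two conditions fails. We use the window $(\ph_-,\chi_1)$ and the sectors
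\[
C=\{g_-\ge c_-,\ g_{\chi_1}\le d\},\qquad C'=\{g_-\le c'_-,\ g_{\chi_1}\ge d'\}.
\]
If the condition on $A_-$ fails, choose $\max_{A_-}g_{\chi_1}<d<d'<l_1$. The arc $A_-$ starts in the interior of $C$ and first meets $\partial C$ on the line $g_-=c_-$. So Lemma \ref{blocks}(a) gives a right block. By Lemma \ref{monotone}, the points $q(\ph_-)$ and $q(\chi_1)$ are interior to $C'$, so Lemma \ref{blocks}(c) gives a left block. If the condition on $A'_-$ fails, choose $l_1<d<d'<\min_{A'_-}g_{\chi_1}$. Now part (a) gives a left block and part (c) gives a right block.

Suppose one of the last two conditions fails. We use the window $(\chi_2,\ph_+)$ and the sectors
\[
C=\{g_{\chi_2}\ge d,\ g_+\le c_+\},\qquad C'=\{g_{\chi_2}\le d',\ g_+\ge c'_+\}.
\]
If the condition on $A_+$ fails, choose $l_2<d'<d<\min_{A_+}g_{\chi_2}$. Part (b) gives a right block and part (c) gives a left block. If the condition on $A'_+$ fails, choose $\max_{A'_+}g_{\chi_2}<d'<d<l_2$. Part (b) gives a left block and part (c) gives a right block.

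In each of the four cases, Proposition \ref{twoblocks} applies. We may therefore assume \eqref{noover}. The functions $u$ and $v$ are continuous on the ridge, so $\gamma$ maps $[u(\ph_1),u(\chi_1)]$ onto $p([\ph_1,\chi_1])$, and similarly at the other three ends. Lemma \ref{monotone} then extends \eqref{noover} to
\begin{equation}
\label{longer}
\begin{aligned}
g_-\circ\gamma&>c_-\ \text{ on }[u(\ph_-),u(\chi_1)], & g_-\circ\gamma&<c'_-\ \text{ on }[v(\ph_-),v(\chi_1)],\\
g_+\circ\gamma&<c_+\ \text{ on }[u(\chi_2),u(\ph_+)], & g_+\circ\gamma&>c'_+\ \text{ on }[v(\chi_2),v(\ph_+)].
\end{aligned}
\end{equation}

\medskip
\noindent\textit{Step 3: two paths along the ridge.} By Lemma \ref{rules} and \eqref{levels}, the state $(u(\ph_-),1,v(\ph_-),1)$ is low and the state $(u(\ph_+),0,v(\ph_+),0)$ is high. We join them by the following five moves. In each move, the inequality comes from Lemma \ref{rules} and compactness.
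\begin{enumerate}[(P1)]
\item Keep $(x,\kappa)=(u(\ph_-),1)$, and move $(x',\kappa')$ to $(v(\chi_1),0)$. By \eqref{levels} and \eqref{longer}, we have $\psi>\ph_-$. So $F<0$.
\item Keep $(x',\kappa')=(v(\chi_1),0)$, and move $x$ to $u(\ph_1)$. By \eqref{ends}, we have $\psi<\chi_1$. So $F'>0$.
\item Follow $(u(\ph),1,v(\ph+\sigma),0)$ for $\ph_1\le\ph\le\chi_2$. Here $F'-F\ge(\ph+\sigma-\psi)-(\ph-\psi)=\sigma$.
\item Keep $(x,\kappa)=(u(\chi_2),1)$, and move $x'$ from $v(\ph_2)$ to $v(\ph_+)$. By \eqref{ends}, we have $\psi>\chi_2$. So $F<0$.
\item Keep $(x',\kappa')=(v(\ph_+),0)$, and move $(x,\kappa)$ to $(u(\ph_+),0)$. By \eqref{levels} and \eqref{longer}, we have $\psi<\ph_+$. So $F'>0$.
\end{enumerate}
This path is positive. Exchanging the roles of the two chords gives a negative path:
\begin{enumerate}[(N1)]
\item Keep $(x',\kappa')=(v(\ph_-),1)$, and move $(x,\kappa)$ to $(u(\chi_1),0)$. Here $\psi>\ph_-$, so $F'<0$.
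\item Keep $(x,\kappa)=(u(\chi_1),0)$, and move $x'$ to $v(\ph_1)$. Here $\psi<\chi_1$, so $F>0$.
\item Follow $(u(\ph+\sigma),0,v(\ph),1)$ for $\ph_1\le\ph\le\chi_2$. Here $F'-F\le-\sigma$.
\item Keep $(x',\kappa')=(v(\chi_2),1)$, and move $x$ from $u(\ph_2)$ to $u(\ph_+)$. Here $\psi>\chi_2$, so $F'<0$.
\item Keep $(x,\kappa)=(u(\ph_+),0)$, and move $(x',\kappa')$ to $(v(\ph_+),0)$. Here $\psi<\ph_+$, so $F>0$.
\end{enumerate}

It remains to check that $(x,x')$ stays in $S$. It starts in $S$, so it is enough to see that $\gamma(x)\ne\gamma(x')$ throughout. In the first two and last two moves of each path, this follows from the strict inequalities \eqref{levels}, \eqref{ends} and \eqref{longer}. For the third moves, recall that $p(\ph)-q(\ph)$ is a positive multiple of $e^{i\ph}$ and that $\sigma+\delta<\frac\pi2$. Hence
\[
\big\langle p(\ph)-q(\ph),e^{i(\ph+\sigma+\pi-\delta)}\big\rangle<0<\big\langle p(\ph)-q(\ph),e^{i(\ph+\sigma+\delta)}\big\rangle .
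\]
This shows that $p(\ph)\ne q(\ph+\sigma)$ and $q(\ph)\ne p(\ph+\sigma)$. Proposition \ref{degree} now finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{precise}}]
By Proposition \ref{flexible}, we only need to treat a $\delta$-round curve $\gamma$, with $\delta\geq0$. Since $p(\ph)\ne q(\ph)$ for all $\ph$, every normal cone has length less than $\pi-2\delta$. These lengths have sum at most $2\pi$, so their supremum $\nu$ also satisfies $\nu<\pi-2\delta$. Choose $\eps>0$ with $6\eps<\pi-2\delta-\nu$ and $\eps<\frac12$.

Let $Q$ be a cyclic $(\delta,\eps)$-thin quadrilateral. If we normalize $p_3=0$ and $p_1=1$, its sides are the vectors $\alpha$, $-(1+\alpha)$, $-\beta$ and $1+\beta$. So $Q$ is convex, and each of its exterior angles is at least $\frac\pi2-\delta-3\eps$.

Choose smooth convex curves $\gamma_n$ converging to $\gamma$ in the Hausdorff metric. The theorem of Greene and Lobb \cite{GL2} states that every smooth Jordan curve inscribes every cyclic quadrilateral. Let $Q_n$ be a copy of $Q$ inscribed in $\gamma_n$. A subsequence converges either to a copy of $Q$ inscribed in $\gamma$ or to a point $P\in\gamma$.

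In the second case, the vertices of $Q_n$ lie on a subarc of $\gamma_n$ that shrinks to $P$. This subarc passes through the endpoints of three consecutive sides of $Q_n$ in order. Its tangent therefore turns by at least the sum of two exterior angles, which is at least $\pi-2\delta-6\eps>\nu$. But every limit of outer normals along these subarcs lies in the normal cone at $P$, so the upper limit of the turning is at most $\nu$. This contradiction shows that $\gamma$ inscribes $Q$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Suppose the theorem fails for $\gamma$ and $\eta$. Then there are cyclic quadrilaterals $Q_n$, none inscribed in $\gamma$, with angles at least $\eta$ and with two opposite sides of length $o(\operatorname{diam}Q_n)$. Label the vertices counterclockwise so that these sides are $p_1p_2$ and $p_3p_4$. The associated numbers $\alpha_n$ and $\beta_n$ tend to zero.

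The angles of $Q_n$ at $p_1$ and $p_3$ are $\pi-\arg\alpha_n+o(1)$ and $\pi-\arg\beta_n+o(1)$. They add up to $\pi$ because $Q_n$ is cyclic, so both lie in $[\eta,\pi-\eta]$. Along a subsequence, we get $\arg\alpha_n\to\frac\pi2+\delta$ and $\arg\beta_n\to\frac\pi2-\delta$ for some $\delta\in(-\frac\pi2,\frac\pi2)$. For every $\eps>0$, the terms of this subsequence are eventually $(\delta,\eps)$-thin. This contradicts Theorem \ref{precise}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{trap}}]
Isosceles trapezoids are cyclic. If the parallel sides of such a trapezoid $Q$ subtend the angle $\theta<\frac\pi2$, then they have length at most $\theta\operatorname{diam}(Q)$, and all angles of $Q$ are within $\theta/2$ of a right angle. The first claim follows from Theorem \ref{main} with $\eta=\frac\pi4$. For the second claim, apply the theorem with the legs as the two short sides and with $\eta$ equal to the smaller angle of the trapezoid.
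\end{proof}

\end{document}
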